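\documentclass{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\B{{\mathbb B}}
\def\A{{\mathcal A}}
\def\eps{\varepsilon}
\def\vc{v_{\rm cr}}
\def\Ec{E_{\rm cr}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]

\title[Martin boundary of many-body operators]{The minimal Martin boundary of many-body Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the minimal positive solutions of $Hh=Eh$ for a many-body Schr\"odinger operator $H$ with any number of particles and with interactions decaying like $|x|^{-\mu}$, $\mu>\sqrt3-1$. Atoms and molecules are included. Every such solution is either a ground state or a distorted exponential, determined by an escape velocity and by a ground state of the escaping clusters. Each direction has a critical energy, given by a variational formula, below which it carries minimal solutions and above which it carries none. We also find the limit of the Martin kernel along non-critical Agmon geodesics. As an example, the Martin boundary of the helium atom is not stable.
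\end{abstract}
\maketitle

\section{Introduction}

We start with the objects to be described. Let $H=-\frac12\Delta+V$ be a Schr\"odinger operator on $\R^d$, let $E_*$ be the bottom of its spectrum, and let $k_t(x,y)$ be the kernel of $e^{-tH}$. This is the transition density of a Brownian motion that loses mass at the rate $V$.

\begin{defi}
A continuous function $h>0$ is $E$-harmonic if $Hh=Eh$ in the sense of distributions. It is minimal if every $E$-harmonic function below $h$ is a multiple of $h$.
\end{defi}

Such a function is $t$-harmonic for the kernel $e^{-H}$, with $t=e^{-E}$.

\begin{defi}
For $E<E_*$, the Green function and the Martin kernel are
\[
G_E(x,y)=\int_0^\infty e^{Et}k_t(x,y)\,dt,\qquad K_E(x,y)=G_E(x,y)/G_E(0,y).
\]
The Martin boundary is the set of limits of $K_E(\cdot,y_n)$ with $|y_n|\to\infty$. It is stable if the class of sequences $(y_n)$ for which this limit exists is the same for all $E<E_*$.
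\end{defi}

The minimal functions with $h(0)=1$ form the minimal Martin boundary, and every $E$-harmonic function is an integral of them; see Pinsky~\cite{Pinsky}. For $V=0$ they are the exponentials $e^{p\cdot x}$ with $|p|^2=-2E$, as in the theorem of Ney and Spitzer~\cite{NS} for random walks. Much less is known when homogeneity is broken along an unbounded set.

\begin{enumerate}
\item The case of one hyperplane was treated by Ignatiouk-Robert~\cite{IR1,IR2}, who found the $t$-Martin boundary of a reflected random walk on a half-space. The walk can escape along the hyperplane. This removes from the boundary a set of directions depending on $t$, and stability fails. For two intersecting lines there are results of Kurkova and Malyshev~\cite{KM} and of Ignatiouk-Robert, Kurkova and Raschel~\cite{IKR}, obtained by planar analytic methods.

\item In higher dimension, the boundary has been found when the variables separate or when there is a large symmetry group. See Molchanov~\cite{Mol}, Picardello and Woess~\cite{PW}, Murata~\cite{Mur}, Murata and Tsuchida~\cite{MT}, and Guivarc'h, Ji and Taylor~\cite{GJT}. Mazzeo and Vasy~\cite{MV} showed that bound states of the factors collapse a part of the boundary of a product.
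\end{enumerate}

The basic operator that is inhomogeneous along many subspaces, with no separation of variables, is the Hamiltonian of $N$ interacting particles. The exponential decay rate of its ground state is known from Agmon~\cite{Ag} and Carmona and Simon~\cite{CS}; see Goto~\cite{Goto} for recent finer asymptotics in a two-cluster region. Its scattering states are classified by the asymptotic completeness theorem of Sigal and Soffer~\cite{SS}, Graf~\cite{Graf} and Derezi\'nski~\cite{Der}. To our knowledge its positive solutions have not been classified, even for three particles.

We prove here an asymptotic completeness theorem for positive solutions. It holds for every finite arrangement of subspaces, under the same decay threshold as Derezi\'nski's theorem. In contrast with scattering theory, some channels do not occur, and we give a variational formula that selects them. Stability is replaced by monotonicity: the minimal boundary grows as $E$ decreases.

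\section{Main results}\label{s:main}

Let $(\Pi_a)_{a\in\A}$ be a finite family of distinct linear subspaces of $\R^d$, called planes. Put $\Pi^a=\Pi_a^\perp$ and write $x=x_a+x^a$ with $x_a\in\Pi_a$, $x^a\in\Pi^a$. We consider
\[
H=-\tfrac12\Delta+V,\qquad V(x)=\sum_{a\in\A}V_a(x^a),
\]
under the following hypotheses.
\begin{enumerate}
\item[(H0)] {\em The family contains $\R^d$ and $\{0\}$ and is closed under intersection.}
\item[(H1)] {\em Each $V_a$ is real and belongs to $L^q_{loc}(\Pi^a)$ for some $q>\max(1,\frac12\dim\Pi^a)$. If $\Pi^a=\{0\}$, then $V_a=0$.}
\item[(H2)] {\em There are $R>0$ and $\mu\in(0,1]$ such that $V_a$ is $C^1$ on $\{|y|\ge R\}$, tends to zero at infinity, and satisfies there $|\nabla V_a(y)|\le C|y|^{-1-\mu}$.}
\item[(H3)] {\em $\mu>\sqrt3-1$.}
\end{enumerate}
Coulomb systems in $\R^3$, with arbitrary masses and charges, satisfy these hypotheses with $\mu=1$. We always assume (H0)--(H2), and we set
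\[
\gamma=2/(2+\mu)\in[2/3,1).
\]
Hypothesis (H3) says exactly that $\gamma<\mu$.

Write $b\le a$ if $\Pi_b\supset\Pi_a$, and let $\Pi_{a(x)}$ be the smallest plane containing $x$. Define
\[
H^a=-\tfrac12\Delta_{\Pi^a}+\sum_{b\le a}V_b(x^b),\qquad I_a(x)=\sum_{b\not\le a}V_b(x^b),\qquad H_a=H-I_a .
\]
Then $H_a=H^a-\frac12\Delta_{\Pi_a}$. Both $H_a$, on $\R^d$, and the subsystem $H^a$, on $\Pi^a$, satisfy our hypotheses. Let $E_a$ be the bottom of the spectrum of $H^a$, with $E_a=0$ if $\Pi^a=\{0\}$. One has $E_a\le E_b$ for $b\le a$; see \cite{HS}. Hence
\[
\Sigma(x)=E_{a(x)}\in[E_*,0]
\]
is lower semicontinuous and homogeneous of degree zero, and $\Sigma\le E_a$ on $\Pi_a$.

We recall some standard facts; see \cite{AS,Sim}. Put $U(x)=\sum_b|V_b(x^b)|$ and let $g_t$ be the Gaussian kernel. By (H1)--(H2), $\sup_x\int g_s(x,y)U(y)\,dy\le C(1+s^{-\beta})$ for some $\beta<1$. So along a Brownian bridge of length $t\le1$, with any endpoints, $\int_0^tU$ has mean at most $Ct^{1-\beta}$. By Khasminskii's lemma, $\exp(\lambda\int_0^tU)$ has mean at most $C_\lambda^{1+t}$ for all $t$. The Feynman--Kac formula then gives
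\be\label{gauss}
C^{-1-t}g_t\le k_t\le C^{1+t}g_t,\qquad\text{and}\qquad k_t\le Ce^{-E_*t}\quad\text{for }t\ge1 .
\ee
A finite positive function $h$ is $E$-harmonic if and only if
\be\label{semi}
h(x)=e^{Et}\int k_t(x,y)h(y)\,dy\qquad\text{for all }x\text{ and }t>0,
\ee
and it then satisfies the Harnack inequality
\be\label{harnack}
h(y)\le e^{C(1+|x-y|)}h(x).
\ee
We denote by $\P^h_x$ the law of the diffusion $X(t)$ started at $x$ with transition density $e^{Et}k_t(x,y)h(y)/h(x)$. Given $X(T)=y$, its law on $[0,T]$ is the bridge $\B^T_{x,y}$, that is, the Brownian bridge weighted by $\exp(-\int_0^TV)$ and normalized. We use the same symbol for a law and its expectation. By \eqref{gauss} and \eqref{harnack}, there is $M_0$ such that
\be\label{speed}
\P^h_x(|X(t)-x|>M_0t)\le Ce^{-t},\qquad t\ge1 .
\ee

We first need the logarithmic asymptotics of $k_t$. They are a time-dependent form of the bounds in \cite{Ag,CS}. Let
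\be\label{action}
S(t,x,y)=\inf\Bigl\{\int_0^t\bigl(\tfrac12|\dot\xi|^2+\Sigma(\xi)\bigr)\,ds:\ \xi(0)=x,\ \xi(t)=y\Bigr\}.
\ee
The integral is called the action of $\xi$, and a path attaining the infimum is called a minimizer.

\begin{prop}\label{ldp}
As $L\to\infty$, $L^{-1}\log k_{Lt}(Lx,Ly)\to-S(t,x,y)$ locally uniformly on $(0,\infty)\times\R^d\times\R^d$.
\end{prop}

Our first theorem describes the paths far more precisely.

\begin{theorem}\label{th1}
Let $h$ be $E$-harmonic. Then $\P^h_x$-almost surely the limit $p=\lim_{t\to\infty}X(t)/t$ exists, and
\be\label{asym}
X(t)=tp+O(t^\gamma).
\ee
If $h$ is minimal, $p$ is a constant independent of $x$.
\end{theorem}

We call $p$ the velocity. For Coulomb forces the error is $O(t^{2/3})$, as in the theorem of Marchal and Saari~\cite{MS} in celestial mechanics.

\begin{defi}
A ground state of $H$ is an $E_*$-harmonic function $\varphi$ with $\varphi(0)=1$ and $\varphi(x)\le e^{o(|x|)}$ as $|x|\to\infty$. On the space $\{0\}$ the ground state is $1$.
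\end{defi}

If $E_*$ is an $L^2$ eigenvalue, its eigenfunction defines a recurrent diffusion and is therefore the only ground state.

Assume (H3). Let $p\ne0$, $a=a(p)$, and let $\varphi$ be a minimal ground state of $H^a$. Let $\Q_x^{p,\varphi}$ be the law under which $X_a$ is a Brownian motion with drift $p$ started at $x_a$, and $X^a$ is an independent diffusion with law $\P^\varphi_{x^a}$. Fix $t_p$ such that $t_p|p^b|\ge R$ for all $b\not\le a$, and put
\[
\Phi(T)=\int_{t_p}^TI_a(tp)\,dt,\qquad W_{p,T}=\exp\Bigl(\Phi(T)-\int_0^TI_a(X(t))\,dt\Bigr).
\]
We shall see that $W_p=\lim_{T\to\infty}W_{p,T}$ exists in $(0,\infty)$ almost surely. Define
\be\label{hp}
h_{p,\varphi}(x)=e^{p\cdot x}\,\varphi(x^a)\,\Q_x^{p,\varphi}[W_p].
\ee
The pair $(p,\varphi)$ is called admissible if $h_{p,\varphi}(0)<\infty$. The main result is the following classification.

\begin{theorem}\label{th2}
Assume (H0)--(H3).
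\begin{itemize}
\item[(i)] If $(p,\varphi)$ is admissible, then $h_{p,\varphi}$ is a minimal $E$-harmonic function with velocity $p$, where $E=\Sigma(p)-\frac12|p|^2$.
\item[(ii)] Every minimal $E$-harmonic function is proportional either to a ground state of $H$, in which case $E=E_*$, or to $h_{p,\varphi}$ for exactly one admissible pair.
\end{itemize}
\end{theorem}

To find the admissible pairs, define the critical speed and the critical energy of a unit vector $\omega$ by
\be\label{vc}
\vc(\omega)^2=\sup_{w}\frac{2\int_0^1\bigl(\Sigma(\omega)-\Sigma(t\omega+w(t))\bigr)\,dt}{\int_0^1|\dot w|^2\,dt},\qquad
\Ec(\omega)=\Sigma(\omega)-\tfrac12\vc(\omega)^2 .
\ee
The supremum is over nonzero $w\in H^1_0([0,1];\R^d)$. It is nonnegative, as one sees by taking $w$ parallel to $\omega$. It depends only on the planes and on the numbers $E_a$. The next lemma often computes it.

\begin{lemma}\label{lem:vc}
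For $b$ with $E_b<\Sigma(\omega)$ put $v_b=\sqrt{2(\Sigma(\omega)-E_b)}/|\omega^b|$. Then $\vc(\omega)\le\max_bv_b$, with $\max\emptyset=0$. If $\Sigma\le\Sigma(\omega)$ on the span of $\omega$ and $\omega_b$, then $\vc(\omega)\ge v_b$. In particular $\Ec(\omega)\le E_*$, and $\vc(\omega)=\max_bv_b$ when $\Sigma(\omega)=0$.
\end{lemma}

\begin{proof}
Note that $E_b<\Sigma(\omega)$ forces $\omega^b\neq0$. Let $\xi=t\omega+w$. Almost everywhere on $\{\xi\in\Pi_b\}$ one has $\dot w^b=-\omega^b$. Taking $b=a(\xi(t))$ gives $2(\Sigma(\omega)-\Sigma(\xi))\le|\dot w|^2\max_bv_b^2$ almost everywhere. For the lower bound take $w=-t\omega^b$ on $[0,s]$ and $w$ affine on $[s,1]$. The quotient in \eqref{vc} is then at least $(1-s)v_b^2$, and we let $s\to0$.
\end{proof}

A vector $p\ne0$ is called supercritical if $|p|>\vc(p/|p|)$, and subcritical if $|p|<\vc(p/|p|)$.

\begin{theorem}\label{th3}
Assume (H0)--(H3).
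\begin{itemize}
\item[(i)] If $p$ is supercritical, then $(p,\varphi)$ is admissible for every minimal ground state $\varphi$ of $H^{a(p)}$.
\item[(ii)] If $p$ is subcritical, then no pair $(p,\varphi)$ is admissible.
\item[(iii)] Every $H^a$ has a minimal ground state.
\end{itemize}
\end{theorem}

Thus for $E<E_*$ the minimal Martin boundary is fibred over the unit sphere by $p/|p|$. The fibre over $\omega$ is empty when $E>\Ec(\omega)$. When $E<\Ec(\omega)$ it is the set of minimal ground states of $H^{a(\omega)}$, which does not depend on $E$.

The last theorem concerns the Martin kernel. For $E<E_*$, a geodesic to $\omega$ is a path from $0$ to $\omega$ that minimizes $\int_0^T(\frac12|\dot\xi|^2+\Sigma(\xi)-E)\,dt$ over all paths and all durations $T$. These are the geodesics of Agmon's metric. They are broken lines, by Lemma~\ref{lem:broken} below. Let $\mathcal P_E(\omega)$ be the set of their initial velocities.

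\begin{theorem}\label{th4}
Assume (H0)--(H3), let $E<E_*$, and suppose that all vectors of $\mathcal P_E(\omega)$ are supercritical. If $|y_n|\to\infty$ and $y_n/|y_n|\to\omega$, then every limit point of $K_E(\cdot,y_n)$ is an integral of functions $h_{p,\varphi}$ with $p$ in the closure of $\mathcal P_E(\omega)$. If moreover $\mathcal P_E(\omega)=\{p\}$ and $H^{a(p)}$ has a single ground state $\varphi$, then
\[
\lim_{n\to\infty}K_E(x,y_n)=h_{p,\varphi}(x)/h_{p,\varphi}(0).
\]
\end{theorem}

Three things are left undetermined. At the single energy $E=\Ec(\omega)$, our only criterion for admissibility is the finiteness of \eqref{hp}. The ground states of a subsystem without a bound state enter as parameters and are not listed. Finally, we do not describe all the non-minimal boundary points.

The use of large deviations in Martin boundary theory follows \cite{IR1}. The phase $\Phi$ is Dollard's~\cite{Dol}, and the way the condition $\gamma<\mu$ is used is that of \cite{Der}. For the classical problem without clusters, a related uniqueness theorem is due to Maderna and Venturelli~\cite{MaV}. Our main tool is a pathwise law of inertia that holds uniformly for all bridges (Lemma~\ref{lem:inertia}), together with a maximum principle for paths obeying it (Lemmas~\ref{lem:trap} and~\ref{lem:max}).

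Section~\ref{s:ex} applies the theorems to the helium atom. Proposition~\ref{ldp} is proved in Section~\ref{s:ldp}, and the four theorems in Sections~\ref{s:1}--\ref{s:4}.

\section{Example}\label{s:ex}

Suppose first that $V$ depends only on the coordinate normal to one hyperplane $\Pi_b$, and that $E_b<0$. By Lemma~\ref{lem:vc}, a nonzero velocity is supercritical if it lies in $\Pi_b$ or if $|p^b|^2>-2E_b$. This is the picture found for reflected walks in \cite{IR2}.

Now consider two electrons and a nucleus of charge $Z\ge2$:
\[
H=-\tfrac12\Delta-\frac Z{|x_1|}-\frac Z{|x_2|}+\frac1{|x_1-x_2|},\qquad x=(x_1,x_2)\in\R^3\times\R^3 .
\]
The proper nonzero planes are $\Pi_1=\{x_1=0\}$, $\Pi_2=\{x_2=0\}$ and $\Pi_3=\{x_1=x_2\}$. One has $E_1=E_2=-Z^2/2$, $E_3=0$ and $-Z^2<E_*<-Z^2/2$. Lemma~\ref{lem:vc} gives
\[
\Ec(\omega)=\begin{cases}E_*&\text{if }\omega\in\Pi_1\cup\Pi_2,\\[1mm]
-\dfrac{Z^2}{2\min(|\omega_1|,|\omega_2|)^2}\le-Z^2&\text{otherwise.}\end{cases}
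\]
Over $\Pi_1$ and $\Pi_2$ the only ground state is $e^{-Z|y|}$. Over $\Pi_3$ there are infinitely many, for instance $\sum_n2^{-n/2}(|y|+\theta\cdot y)^n/(n!)^2$ with $|\theta|=1$ and $y=(x_1-x_2)/\sqrt2$. So the parameter $\varphi$ cannot be dropped from Theorem~\ref{th2}.

Let $-Z^2<E<E_*$ and put $\alpha=\sqrt{-2E-Z^2}\in(0,Z)$. The function
\[
F(x)=Z\min(|x_1|,|x_2|)+\alpha\max(|x_1|,|x_2|)
\]
is $\sqrt{-2E}$-Lipschitz, and it is $\alpha$-Lipschitz on $\Pi_1$ and on $\Pi_2$. Hence $\frac d{dt}F(\xi)\le\frac12|\dot\xi|^2+\Sigma(\xi)-E$ almost everywhere along any path. If $0<|\omega_1|<|\omega_2|$, exactly one path from $0$ to $\omega$ gives equality throughout. It runs along $\Pi_1$ with velocity $p=(0,\alpha\omega_2/|\omega_2|)$ and then leaves with velocity $\nabla F(\omega)$. By Theorem~\ref{th4}, the Martin kernel has a limit in the direction $\omega$, and this limit depends only on $\omega_2/|\omega_2|$.

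If instead $\omega$ lies on none of the three planes and $E<\Ec(\omega)$, the same argument applies with $F(x)=p\cdot x$ and $p=\sqrt{-2E}\,\omega$. The only geodesic is the segment, and the limit is proportional to $h_{p,1}$. It determines $\omega$. So a sequence that alternates between two such directions, with $|\omega_1|<|\omega_2|$ and the same $\omega_2/|\omega_2|$, converges at some energies and not at others. We have obtained the following statement.

\begin{prop}
For $-Z^2<E<E_*$, the minimal Martin boundary of helium is parametrized by the two unit $2$-spheres of $\Pi_1$ and $\Pi_2$. For $E<-Z^2$ it contains in addition a family parametrized by a nonempty open subset of the $5$-sphere. The Martin boundary is not stable.
\end{prop}

\section{Proof of Proposition~\ref{ldp}}\label{s:ldp}

\begin{lemma}\label{lem:broken}
The function $S$ is continuous and minimizers exist. Every minimizer consists of at most $2^{|\A|}$ affine pieces. If on a closed time interval a minimizer $\xi$ meets no $\Pi_b$ with $b\not\le a$, then $\xi_a$ is affine there.
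\end{lemma}

\begin{proof}
Existence holds because $\Sigma$ is bounded and lower semicontinuous. Continuity follows by adding short segments at the ends and changing time linearly.

Among the planes that a minimizer visits during the open time interval, choose $\Pi_a$ with the least $E_a$. Between the infimum and the supremum of the visiting times, replace the path by its chord, which lies in $\Pi_a$. This does not increase $\int\Sigma$, and it strictly decreases $\int|\dot\xi|^2$ unless the path was affine. So the path is affine there. At most two open intervals remain, and on each of them fewer planes are visited. Induction gives the bound on the number of pieces.

In the last assertion, a small variation with values in $\Pi_a$ leaves $\Sigma(\xi)$ unchanged. So $\xi_a$ is a local minimizer of $\int|\dot\xi_a|^2$.
\end{proof}

Let $(t_L,x_L,y_L)\to(t,x,y)$ and put $\ell_L=L^{-1}\log k_{Lt_L}(Lx_L,Ly_L)$. We must show that $\ell_L\to-S(t,x,y)$.

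\smallskip\noindent{\em Lower bound.} Take a minimizer $\xi$. Except at finitely many times, $\dot\xi$ and $a(\xi)$ are locally constant. Remove the $\delta$-neighbourhoods of these times and of $0$ and $t$. Apply the Chapman--Kolmogorov equation at the cutting times, with intermediate points in unit balls centred on $L\xi$. By \eqref{gauss}, the removed intervals contribute a factor at least $e^{-C\delta L-o(L)}$.

On a remaining interval, of length $\tau$, the path has a constant velocity $v$ and a constant index $a$. In the Feynman--Kac formula keep only the paths for which $|X^a|<\rho$ and $X_a$ stays within $L^{2/3}$ of the dilated segment. Along them $I_a=o(1)$, and the remaining weight factorizes. The $\Pi_a$ factor is $\exp(-\frac12L\tau|v|^2+o(L))$. The $\Pi^a$ factor is at least $c_\rho\exp(-L\tau E_{a,\rho})$, where $E_{a,\rho}$ is the first Dirichlet eigenvalue of $H^a$ in the ball of radius $\rho$. Since $E_{a,\rho}\downarrow E_a$, letting $\rho\to\infty$ and $\delta\to0$ gives $\liminf\ell_L\ge-S(t,x,y)$.

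\smallskip\noindent{\em Upper bound.} Let $F$ be Lipschitz with $E_*\le F\le\Sigma$. We claim that, as quadratic forms,
\be\label{form}
H\ge F(\cdot/L)-\eps_L,\qquad\eps_L\to0 .
\ee
By the IMS localization formula~\cite{HS}, it suffices to check this on balls of radius $\sqrt L$, uniformly in the centre $z$. Let $\Pi_a$ be the intersection of the planes $\Pi_b$ with $|z^b|\le2\sqrt L$. Then $|z^a|\le C\sqrt L$, and $I_a=o(1)$ on the ball. So on this ball $H\ge E_a-o(1)$, while $E_a\ge\Sigma(z_a/L)\ge F(\cdot/L)-o(1)$. This proves \eqref{form}.

Define $S_F$ by \eqref{action} with $F$ in place of $\Sigma$, and put
\[
\psi(s,z)=\min\{S_F(s+\delta,x,z)-E_*(s+\delta),\,M\},\qquad\Psi(s,z)=L\psi(s/L,z/L).
\]
On bounded time intervals $\psi$ is bounded and Lipschitz. It satisfies $\partial_s\psi+\frac12|\nabla\psi|^2\le F-E_*$ almost everywhere, and $\psi(0,x)\le C\delta$. Let $f_s=e^{\Psi(s,\cdot)}e^{-s(H-E_*)}k_1(Lx_L,\cdot)$. By \eqref{form},
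\[
\tfrac12\tfrac d{ds}\|f_s\|_2^2=\bigl(f_s,(\partial_s\Psi+\tfrac12|\nabla\Psi|^2-H+E_*)f_s\bigr)\le\eps_L\|f_s\|_2^2 .
\]
At $s=Lt_L-2$, take the scalar product of $f_s$ with $e^{-\Psi(s,\cdot)}k_1(\cdot,Ly_L)$. The Cauchy--Schwarz inequality and \eqref{gauss} give $\limsup\ell_L\le-E_*t-\psi(t,y)+C\delta$. Let $M\to\infty$, $\delta\to0$ and finally $F\uparrow\Sigma$. Then $S_F\uparrow S$, by compactness of the paths of bounded action. The proposition is proved.

\section{Proof of Theorem~\ref{th1}}\label{s:1}

Write $\br t=1+t$. The following definition says that momentum along $\Pi_a$ is almost conserved as long as the path is far from the planes that could change it.

\begin{defi}
A continuous path $w$ on an interval $J\subset[0,\infty)$ is a $K$-trajectory if the following holds for every $a\in\A$ and every $[s,t]\subset J$ with $\br t\le4\br s$. If $|w^b|\ge K\br t^\gamma$ on $[s,t]$ for all $b\not\le a$, then on $[s,t]$ the path $w_a$ is within $K\br t^\gamma$ of an affine function.
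\end{defi}

\begin{lemma}\label{lem:inertia}
For every $\eps>0$ there is $K$ such that, for all $x,y$ and all integers $T\geq1$, the following holds with $\B^T_{x,y}$-probability at least $1-\eps$.
\begin{itemize}
\item[(a)] $X$ is a $K$-trajectory on $[0,T]$.
\item[(b)] For each integer $n<T$, on $[n,n+1]$ the path is within $K\br n^\gamma$ of its chord, and $\int_n^{n+1}U(X)\,dt\le K\br n$.
\end{itemize}
The same is true for the bridges of $H_a$, and on $[0,\infty)$ for every $\P^h_x$.
\end{lemma}

\begin{proof}
Given the positions at integer times, each unit piece has a density with respect to the Brownian bridge that is bounded in $L^2$, uniformly in the endpoints. So the two quantities in (b) have uniformly exponential tails, and (b) follows by a union bound.

For (a), let $f\in H^1_0([0,T];\R^d)$ be deterministic. The Cameron--Martin formula gives
\be\label{CM}
\B^T_{x,y}\Bigl[\exp\Bigl(\int\dot f\cdot dX-\tfrac12\int|\dot f|^2-\int\bigl(V(X-f)-V(X)\bigr)\Bigr)\Bigr]=1 .
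\ee
We use the tents $f(t)=\sqrt r\,(1-|t-m|/r)_+\,e$ supported in $[0,T]$. Here $r=2^j$ with $j\in\Z$, $m\in r\Z$, and $\pm e$ belongs to a fixed orthonormal basis of some $\Pi_a$. The first two terms of the exponent equal $-r^{-1/2}e\cdot D-1$, where
\[
D=X(m+r)-2X(m)+X(m-r).
\]
By Markov's inequality, outside an event of probability $Ce^{-\lambda}$, the exponent in \eqref{CM} is at most $\lambda+2\log\br m+2|j|$ for all these tents at once. We work outside this event.

Suppose that $|X^b|\ge K\br t^\gamma$ on $[s,t]$ for all $b\not\le a$. Take a tent with values in $\Pi_a$ and support in $[s,t]$. It does not change $X^b$ for $b\le a$. If $K$ is large, then $K\br t^\gamma\ge2\sqrt r+2R$, and (H2) gives $\int|V(X-f)-V(X)|\le Cr^{3/2}\br t^{-\gamma(1+\mu)}$. Since $\gamma(1+\mu)=2-\gamma$, we get
\[
|D_a|\le\delta_r:=C\sqrt r\,(1+\lambda+\log\br t+|j|)+Cr^2\br t^{\gamma-2}.
\]
Let $r_0$ be the largest power of two with $r_0\le(t-s)/2$. For dyadic $r\le r_0$ let $Y_r$ be the linear interpolation of $X_a$ on $r\Z\cap[s,t]$, with its first and last pieces prolonged to $s$ and $t$. Then $Y_{r_0}$ is within $C\delta_{r_0}$ of an affine function, $|Y_{r/2}-Y_r|\le C\delta_{r/2}$, and $Y_r\to X_a$ uniformly as $r\to0$. As $\gamma>1/2$, we have $\sum_{r\le r_0}\delta_r\le C(1+\lambda)\br t^\gamma$. This proves (a).

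The proof applies equally to $H_a$. Finally, on $[0,T]$ the law $\P^h_x$ is a mixture of bridges, and the events in question decrease with $T$.
\end{proof}

The next two lemmas are deterministic. In the first one, and in the proof of the second, we translate time by one unit. Thus $t\ge1$, and $\br t$ is read as $t$.

\begin{lemma}\label{lem:trap}
Fix $K$. Let $w_k$ be $K$-trajectories on closed intervals $J_k$, bounded or not, with left ends $s_k$. Let $t_k\in J_k$, $L_k=|w_k(t_k)|$ and $\theta_k\in[0,1]$. Suppose that
\[
L_kt_k^{-\gamma}\to\infty,\qquad w_k(t_k)/L_k\to y,\qquad w_k(s_k)/L_k\to0,
\]
and that, uniformly on $J_k$,
\be\label{barrier}
|w_k(t)|\le(1+o(1))L_k\psi_k(t/t_k),\qquad\psi_k(\sigma)=\theta_k\sigma+(1-\theta_k)\sigma^\gamma .
\ee
Then $w_k(t)/t=(L_k/t_k)(y+o(1))$, uniformly for $t\in J_k$ with $t\ge t_k$.
\end{lemma}

\begin{proof}
Put $z_k(\sigma)=w_k(t_k\sigma)/L_k$ and $f_k=y\cdot z_k$. Let $a=a(y)$, and choose $\kappa>0$ with $|y^b|\ge2\kappa$ for $b\not\le a$. Call $\sigma\in J_k/t_k$ good if $|z_k(\sigma)-\sigma y|\le\kappa\sigma$. At a good time, $|z_k^b|\ge\kappa\sigma$ for $b\not\le a$. Since $y\in\Pi_a$, the definition of a $K$-trajectory gives the following for large $k$, with $\eps_k=Kt_k^\gamma/L_k\to0$.
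\begin{itemize}
\item[$(*)$] On an interval $[\sigma_1,\sigma_2]$ of good times with $\sigma_1\ge\frac12$ and $\sigma_2\le4\sigma_1$, the function $f_k$ is within $\eps_k\sigma_2^\gamma$ of an affine function.
\end{itemize}

Let $r_k$ be the largest $r\le\frac12$ such that $[1-r,1+r]$ consists of good times. Uniformly in $r\le r_k$, by $(*)$ and \eqref{barrier},
\begin{align*}
2-o(1)&\le f_k(1+r)+f_k(1-r)\le|z_k(1+r)|+|z_k(1-r)|\\
&\le\psi_k(1+r)+\psi_k(1-r)+o(1)\le2-\gamma(1-\gamma)(1-\theta_k)r^2+o(1).
\end{align*}
Hence $f_k$, $|z_k|$ and $\psi_k$ differ by $o(1)$ at $1\pm r$, and $(1-\theta_k)r^2=o(1)$. The last relation gives $(1-\theta_k)r=o(1)$, and so $\psi_k(1\pm r)=1\pm r+o(1)$. As $|z_k-\sigma y|^2=|z_k|^2-2\sigma f_k+\sigma^2$, we obtain
\be\label{local}
z_k(\sigma)=\sigma y+o(1)\qquad\text{on }[1-r_k,1+r_k].
\ee
In particular $1-r_k\ne s_k/t_k$, and at both ends the inequality defining good times is strict. So either $1+r_k$ is the right end of $J_k/t_k$, and we are done, or $r_k=\frac12$.

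In the second case let $\sigma^*$ be the supremum of the $\sigma$ such that $[\frac12,\sigma]$ consists of good times. For $j\ge0$ with $2^j\le\sigma^*$, let $\ell_j$ be the affine function given by $(*)$ on $[2^{j-1},\min(2^{j+1},\sigma^*)]$. By \eqref{local}, $\ell_0$ has slope $1+o(1)$ and intercept $o(1)$. Comparing $\ell_j$ and $\ell_{j+1}$ on $[2^j,2^{j+1}]$, we see that their slopes differ by $O(\eps_k2^{j(\gamma-1)})$ and their intercepts by $O(\eps_k2^{j\gamma})$. Summing over $j$ gives $f_k(\sigma)=(1+o(1))\sigma$, uniformly for $1\le\sigma\le\sigma^*$.

For $\sigma\ge1$, \eqref{barrier} also gives $|z_k(\sigma)|\le(1+o(1))\sigma$. Therefore $z_k(\sigma)/\sigma=y+o(1)$ uniformly up to $\sigma^*$. By continuity, $\sigma^*$ is the right end of $J_k/t_k$.
\end{proof}

\begin{lemma}\label{lem:max}
There is $A\geq1$, depending only on the planes and on $\gamma$, such that every $K$-trajectory on a compact interval $[s,T]$ satisfies
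\[
|w(t)|\le A\Bigl[\Bigl(K+\frac{|w(s)|}{\br s^\gamma}\Bigr)\br t^\gamma+\frac{|w(T)|}{\br T}\br t\Bigr],\qquad s\le t\le T .
\]
\end{lemma}

\begin{proof}
If $K'\ge\max(K,1)$, then $w/K'$ is a $1$-trajectory; the same holds for any $K'\ge K>0$, directly from the definition. So we may assume that $K=1$ and $|w(s)|\le s^\gamma$, and must bound $|w(t)|/(t^\gamma+\eta t)$, where $\eta=|w(T)|/T$. Suppose that along a sequence of such paths the maximum $A_k$ of this ratio tends to infinity, and let it be attained at $t_k$. Lemma~\ref{lem:trap} applies with $L_k=A_k(t_k^\gamma+\eta_kt_k)$ and $\theta_k=\eta_kt_k/(t_k^\gamma+\eta_kt_k)$. At the right end of the interval it gives $\eta_k=(1+o(1))L_k/t_k>\frac12A_k\eta_k$, which is impossible.
\end{proof}

We also need invariance under Galilean transformations. For $p\in\R^d$ fix $\kappa_p>0$ such that $|p^b|\ge2\kappa_p$ for all $b\not\le a(p)$.

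\begin{lemma}\label{lem:galilei}
Given $p$ and $K$, there is $T_0$ with the following property. If $\xi$ is a $K$-trajectory on $J\subset[T_0,\infty)$, and $w(t)=\xi(t)-tp$ satisfies $|w(t)|\le\kappa_pt$ on $J$, then $w$ is a $K$-trajectory on $J$.
\end{lemma}

\begin{proof}
For $b\le a(p)$ one has $\xi^b=w^b$. For the other $b$ one has $|\xi^b|\ge\kappa_ps\ge K\br t^\gamma$ on $[s,t]$, when $s\ge T_0$ and $\br t\le4\br s$. So the distance condition for $w$ implies the one for $\xi$. The two paths differ by an affine function.
\end{proof}

We now prove the theorem. By Lemma~\ref{lem:inertia}, almost surely (a) and (b) hold on $[0,\infty)$ for some $K$. By \eqref{speed}, the Borel--Cantelli lemma and (b), $v=\limsup|X(t)|/t$ is finite. If $v=0$, the velocity is zero. Otherwise choose $t_k\to\infty$ with $X(t_k)/t_k\to vy$, $|y|=1$. Lemma~\ref{lem:trap}, with $J_k=[\sqrt{t_k},\infty)$ and $\theta_k=1$, shows that $X(t)/t\to p=vy$.

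By Lemma~\ref{lem:galilei}, $w(t)=X(t)-tp$ is a $K$-trajectory on some half-line $[s,\infty)$. Letting $T\to\infty$ in Lemma~\ref{lem:max} gives \eqref{asym}.

The last assertion follows from a classical criterion, which we shall use again:
\be\label{01}
h\text{ is minimal}\iff\text{every shift-invariant event has }\P^h_x\text{-probability }0\text{ or }1 .
\ee
Indeed, for an invariant event $B$, the function $h(x)\P^h_x(B)$ satisfies \eqref{semi} and is at most $h$. This proves the direct implication, and shows that the null invariant events do not depend on $x$. Conversely, if $h'\le h$ is $E$-harmonic, then $(h'/h)(X(t))$ is a bounded martingale with an invariant limit. Theorem~\ref{th1} is proved.

\section{Proof of Theorem~\ref{th2}}\label{s:2}

We first identify the solutions with velocity zero, then treat $H_a$, and finally pass from $H_a$ to $H$.

\begin{lemma}\label{lem:rest}
An $E$-harmonic function $\varphi$ with $\varphi(0)=1$ is a ground state if and only if its velocity is almost surely zero.
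\end{lemma}

\begin{proof}
Let $\varphi$ be a ground state. Since $S(1,0,y)\ge E_*+\frac12|y|^2$, Proposition~\ref{ldp} gives $\P^\varphi_0(\eps t\le|X(t)|\le M_0t)\le e^{-\eps^2t/2+o(t)}$. With \eqref{speed}, this shows that the velocity is zero.

Conversely, suppose that the velocity is zero. Formula \eqref{semi} and $S(1,0,0)=E_*$ give $E\le E_*$. By \eqref{gauss} and \eqref{harnack}, $\P^\varphi_0(|X(t)|\le\eps t)\le Ct^de^{(E-E_*+C\eps)t}$. The left side tends to one, so $E=E_*$.

Assume that $\varphi(y_k)\ge e^{cL_k}$ with $c>0$ and $L_k=|y_k|\to\infty$. By \eqref{harnack}, along a subsequence $L_k^{-1}\log\varphi(L_k\,\cdot)$ converges locally uniformly to a Lipschitz function $f$, and $y_k/L_k\to y$. Then $f(0)=0$ and $f(y)>0$. Put $S_0(t,x,z)=S(t,x,z)-E_*t\ge0$. By \eqref{semi} and Proposition~\ref{ldp},
\be\label{dom}
f(x)\ge f(z)-S_0(t,x,z)\qquad\text{for all }t,x,z .
\ee
The set $\mathcal Z=\{\Sigma=E_*\}$ is a union of planes. For $z\in\mathcal Z$ we have $S_0(t,0,z)=|z|^2/2t$, so $f\le0$ on $\mathcal Z$.

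With $\P^\varphi_{y_k}$-probability at least $\frac12$, the path is a $K$-trajectory with velocity zero and $|X(L_k)|\le(M_0+1)L_k$. Lemma~\ref{lem:max} on $[L_k,T]$, with $T\to\infty$, then gives $|X(\Lambda L_k)|\le C\Lambda^\gamma L_k$ for all $\Lambda\ge1$. By Proposition~\ref{ldp} there is thus a point $z$ with
\[
|z|\le C\Lambda^\gamma,\qquad f(y)\le f(z)-S_0(\Lambda,y,z).
\]
In particular $S_0(\Lambda,y,z)\le C\Lambda^\gamma$. Outside $\mathcal Z$, the function $\Sigma-E_*$ is bounded below by a positive constant. So for large $\Lambda$ a minimizer from $y$ to $z$ visits some $z'\in\mathcal Z$ at a time $t'<\Lambda$. By \eqref{dom},
\[
f(y)\le f(z)-S_0(\Lambda-t',z',z)\le f(z')\le0,
\]
a contradiction.
\end{proof}

From now on (H3) holds, $p\ne0$ is fixed, $a=a(p)$, and $w(t)=X(t)-tp$.

\begin{lemma}\label{lem:product}
Up to constant factors, the minimal positive eigenfunctions of $H_a$ with velocity $p$ are the functions $u(x)=e^{p\cdot x}\varphi(x^a)$, where $\varphi$ is a minimal ground state of $H^a$. The eigenvalue is $E_a-\frac12|p|^2$, and $\P^u_x=\Q^{p,\varphi}_x$.
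\end{lemma}

\begin{proof}
Let $u$ be minimal. We use the translation argument of Choquet and Deny. For $e\in\Pi_a$, the solution $u(\cdot+e)$ is at most $Cu$ by \eqref{harnack}, so it is a multiple of $u$. Hence $u=e^{p'\cdot x}\varphi(x^a)$ with $p'\in\Pi_a$, and $\varphi$ is a minimal positive eigenfunction of $H^a$. Under $\P^u_x$, $X_a$ is a Brownian motion with drift $p'$, and $X^a$ is independent with law $\P^\varphi_{x^a}$. By Lemma~\ref{lem:rest} for $H^a$, the velocity is $p$ if and only if $p'=p$ and $\varphi/\varphi(0)$ is a ground state.

Conversely, let $u$ have the stated form, and let $u'\le u$ be a positive solution. Then $r=u'/u$ satisfies $r(x)=\P^u_x[r(X(t))]$. For $e\in\Pi_a$, the laws of $X(t)$ started at $x$ and at $x+e$ differ by $O(t^{-1/2})$ in total variation. So $r$ depends only on $x^a$, and it is constant because $\varphi$ is minimal.
\end{proof}

If $|w(t)|\le C\br t^\gamma$, then (H2) gives, for $t$ larger than a constant depending only on $C$ and $p$,
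\be\label{tidal}
|I_a(X(t))-I_a(tp)|\le C't^{\gamma-1-\mu}.
\ee
This is integrable by (H3). So by Theorem~\ref{th1}, $W_p$ exists in $(0,\infty)$ almost surely under every diffusion of $H$ or $H_a$ with velocity $p$. Since $\Phi(T+s)-\Phi(T)\to0$, the time shift $\vartheta_s$ acts on it by
\be\label{cocycle}
W_p=\exp\Bigl(-\int_0^sI_a(X(t))\,dt\Bigr)\,W_p\circ\vartheta_s .
\ee

\begin{lemma}\label{lem:transfer}
Let $u$ be $E$-harmonic for $H_a$ with velocity $p$, and put $h(x)=u(x)\P^u_x[W_p]$. If $h(0)<\infty$, then $h$ is $E$-harmonic for $H$, and
\be\label{equiv}
\P^h_x=\frac{W_p}{\P^u_x[W_p]}\,\P^u_x,\qquad u(x)=h(x)\P^h_x[W_p^{-1}].
\ee
In particular $h$ has velocity $p$, and $h$ is minimal if and only if $u$ is. The same holds with $H$ and $H_a$ exchanged and $W_p$ replaced by $W_p^{-1}$.
\end{lemma}

\begin{proof}
Let $F\ge0$ depend on the path up to time $s$, and let $\mathbb W_x$ be Wiener measure. By \eqref{cocycle} and the Markov property,
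\[
u(x)\P^u_x[FW_p]=\mathbb W_x\bigl[F\,e^{-\int_0^s(V-E)}\,h(X(s))\bigr].
\]
For $F=1$ this is \eqref{semi}, with values in $(0,\infty]$. Since $k_1(x,\cdot)\le C_xk_2(0,\cdot)$, the function $h$ is finite everywhere. For general $F$ it is the first formula of \eqref{equiv}, which implies the second. The two laws are equivalent, so \eqref{01} applies. The argument is symmetric in $H$ and $H_a$.
\end{proof}

Lemmas~\ref{lem:product} and~\ref{lem:transfer} prove assertion (i). They also prove the uniqueness in (ii), because $h$ determines $p$, and then $u$ by \eqref{equiv}. It remains to show that the inverse transformation is always finite. Let $k_{a,t}$ be the kernel of $e^{-tH_a}$.

\begin{lemma}\label{lem:lower}
For every $M$ there is $c>0$ such that, for all large integers $T$,
\[
e^{\Phi(T)}k_T(0,y)\ge c\,k_{a,T}(0,y)\qquad\text{if }|y-Tp|\le MT^\gamma .
\]
\end{lemma}

\begin{proof}
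The ratio $e^{\Phi(T)}k_T(0,y)/k_{a,T}(0,y)$ is the mean of $W_{p,T}$ under the bridge of $H_a$. Under this bridge $w$ is again a bridge of $H_a$, from $0$ to $y-Tp$, because $p\in\Pi_a$. By Lemma~\ref{lem:inertia}, with probability at least $\frac12$ the path $w$ satisfies (a) and $X$ satisfies (b). On this event Lemma~\ref{lem:max} gives $|w(t)|\le C\br t^\gamma$ on $[0,T]$. Using (b) for bounded times and \eqref{tidal} afterwards, we get $|\log W_{p,T}|\le C''$, with $C''$ independent of $T$ and $y$.
\end{proof}

Let $h$ be a minimal $E$-harmonic function for $H$. If its velocity is zero, Lemma~\ref{lem:rest} applies. Suppose that the velocity is $p\ne0$. The variable $\limsup|w(t)|/t^\gamma$ is finite and shift-invariant, so by \eqref{01} it is less than some constant $M$. Fatou's lemma, Lemma~\ref{lem:lower} and \eqref{semi} give
\be\label{fatou}
h(0)\P^h_0[W_p^{-1}]\le\liminf_{T\to\infty}e^{ET-\Phi(T)}\int_{|y-Tp|\le MT^\gamma}k_{a,T}(0,y)h(y)\,dy\le\frac{h(0)}c .
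\ee
By Lemma~\ref{lem:transfer}, $u(x)=h(x)\P^h_x[W_p^{-1}]$ is minimal for $H_a$ with velocity $p$, and $h(x)=u(x)\P^u_x[W_p]$. By Lemma~\ref{lem:product}, $h$ is a multiple of some $h_{p,\varphi}$. Theorem~\ref{th2} is proved.

\section{Proof of Theorem~\ref{th3}}\label{s:3}

For a path $\xi(t)=tp+w(t)$ put
\[
\mathcal J_T(w)=\int_0^T\bigl(\tfrac12|\dot w|^2+\Sigma(tp+w)-\Sigma(p)\bigr)\,dt .
\]
It differs from the action of $\xi$ by terms that depend only on $T$ and on the endpoints. By \eqref{vc} and homogeneity, if $p$ is supercritical there is $c>0$ such that
\be\label{gap}
\mathcal J_T(w)\ge c\int_0^T|\dot w|^2\,dt\qquad\text{for all }T\text{ and }w\in H^1_0([0,T];\R^d).
\ee
If $p$ is subcritical, then $\mathcal J_1(w)<0$ for some $w\in H^1_0$, that is,
\be\label{sub}
S(1,0,p)<\Sigma(p)+\tfrac12|p|^2 .
\ee

\begin{lemma}\label{lem:stable}
Let $p$ be supercritical and $0<\kappa\le\kappa_p$. There is $\eta>0$ such that every minimizer on $[0,1]$ with $\xi(0)=0$ and $|\xi(1)-p|\le\eta$ satisfies $|\xi(t)-tp|<\kappa t$ for $0<t\le1$.
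\end{lemma}

\begin{proof}
Otherwise there are minimizers $tp+w_k$ with $w_k(1)\to0$, and last times $\tau_k\in(0,1)$ at which $|w_k(\tau_k)|=\kappa\tau_k$. If a subsequence of $\tau_k$ stays away from zero, we obtain in the limit a minimizer from $0$ to $p$ other than the segment. This contradicts \eqref{gap}. So $\tau_k\to0$.

Replace $w_k$ by $w_k(\tau_k\,\cdot)/\tau_k$. It corresponds to a minimizer on $[0,1/\tau_k]$, and $|w_k(t)|\le\kappa t$ for $t\ge1$. For $t\geq1$ this minimizer meets no $\Pi_b$ with $b\not\le a$, and its component in $\Pi^b$ is $w_k^b$ for $b\le a$. By the last assertion of Lemma~\ref{lem:broken}, $w_k$ is therefore a $1$-trajectory on $[1,1/\tau_k]$. Lemma~\ref{lem:max} gives $|w_k(t)|\le Ct^\gamma+o(1)t$ there.

A subsequence converges locally uniformly to a path $w$ such that $tp+w$ is a minimizer on every $[0,T]$, $|w(1)|=\kappa$, and $w(t)=O(t^\gamma)$. By Lemma~\ref{lem:broken}, $w$ has finitely many affine pieces. So $w(t)$ equals a constant $z$ for large $t$.

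Let $\Pi_b$ be the smallest plane containing $p$ and $z$. For large $t$ we have $\Sigma(tp+z)=E_b\ge\Sigma(p)$. The competitor that stays at $0$ until time $T-1$ and then moves to $z$ shows that $\mathcal J_T(w)$ is bounded above. Hence $E_b=\Sigma(p)$, and $\Sigma\le\Sigma(p)$ on $\Pi_b$. The competitor $tz/T$ now gives $\mathcal J_T(w)\le|z|^2/2T$. Returning linearly from $z$ to $0$ during $[T,2T]$ adds at most $|z|^2/2T$. By \eqref{gap}, $c\kappa^2\le|z|^2/T$ for all large $T$, which is false.
\end{proof}

Large deviations control a bridge of length $T$ only at times of order $T$. The next lemma controls it at all times beyond a fixed one.

\begin{lemma}\label{lem:cone}
Let $p$ be supercritical and $0<\kappa\le\kappa_p$. There is $\eta>0$ with the following property. For every $\eps>0$ there is $T_0$ such that, for all integers $T\ge T_0$ and all $y$ with $|y-Tp|\le\eta T$,
\[
\B^T_{0,y}\bigl(|X(t)-tp|\le\kappa t\ \text{ for }T_0\le t\le T\bigr)\ge1-\eps .
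\]
\end{lemma}

\begin{proof}
Let $\eta_0<\kappa/4$ be given by Lemma~\ref{lem:stable} for $\kappa/2$. Choose an integer $\Lambda\ge2$ and $\eta>0$ with $A(\kappa\Lambda^{\gamma-1}+\eta)\le\eta_0/2$. Let $\mathcal G$ be the event of Lemma~\ref{lem:inertia}, of probability at least $1-\eps/2$. The integer $T_0$ will be large in terms of its constant $K$.

Suppose that $\mathcal G$ holds and that $|w(t)|>\kappa t$ for some $t\in[T_0,T]$. By (b), there is an integer $n\in[T_0,T)$ with $|w(n)|>\kappa n/2$. Take the last one. By (b) again, $|w(t)|\le\kappa t$ on $[n+1,T]$. Lemmas~\ref{lem:galilei} and~\ref{lem:max} give on this interval
\[
|w(t)|\le A\bigl[(K+\kappa\br{n+1}^{1-\gamma})\br t^\gamma+\eta\br t\bigr].
\]
Put $N=\min(\Lambda n,T)$. If $T_0$ is large, our choice of $\Lambda$ and $\eta$ yields $|w(N)|\le\eta_0N$. So one of the events
\[
B_n=\{|w(n)|>\kappa n/2,\ |w(N)|\le\eta_0N\},\qquad T_0\le n<T,
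\]
occurs. It suffices to show that $B_n$ has probability at most $e^{-cn}$ for large $n$, uniformly in $T$ and $y$.

Condition on $X(N)=Ny'$ with $|y'-p|\le\eta_0$, and put $s=n/N\in[1/\Lambda,1)$. The density of $X(n)$ at $Nz$ is
\[
k_n(0,Nz)\,k_{N-n}(Nz,Ny')/k_N(0,Ny'),
\]
and we must integrate it over $|z-sp|\ge\kappa s/2$. By \eqref{gauss}, large $z$ contribute at most $e^{-N}$. The whole integral is at most $e^{-N}$ when $s$ is close enough to $1$, since then $|z-y'|\ge\kappa/8$. On the remaining compact set of triples $(s,z,y')$, the continuous function
\[
S(s,0,z)+S(1-s,z,y')-S(1,0,y')
\]
is positive by Lemma~\ref{lem:stable}. Proposition~\ref{ldp} gives the required bound.
\end{proof}

\noindent{\em Proof of (i).} Let $|y-Tp|\le MT^\gamma$, with $T$ a large integer. By Lemmas~\ref{lem:cone} and~\ref{lem:inertia}, there are $K$ and $T_0$ such that, with $\B^T_{0,y}$-probability at least $\frac12$, properties (a) and (b) hold and $|w(t)|\le\kappa_pt$ on $[T_0,T]$. Increasing $T_0$ if necessary, Lemmas~\ref{lem:galilei} and~\ref{lem:max} then give $|w(t)|\le C\br t^\gamma$ on $[T_0,T]$. As in Lemma~\ref{lem:lower}, $|\log W_{p,T}|$ is bounded on this event. Hence
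\[
\frac{k_{a,T}(0,y)}{e^{\Phi(T)}k_T(0,y)}=\B^T_{0,y}[W_{p,T}^{-1}]\ge c .
\]
Now repeat \eqref{fatou} with $H$ and $H_a$ exchanged, for the minimal function $u=e^{p\cdot x}\varphi(x^a)$. This gives $\Q_0^{p,\varphi}[W_p]\le1/c$.

\smallskip\noindent{\em Proof of (ii).} Let $(p,\varphi)$ be admissible, and put $h=h_{p,\varphi}$ and $u=e^{p\cdot x}\varphi(x^a)$. By \eqref{cocycle} and martingale convergence,
\[
e^{-\int_0^TI_a(X)\,dt}\,h(X(T))/u(X(T))\longrightarrow W_p\qquad\Q_0^{p,\varphi}\text{-a.s.}
\]
Here $\int_0^TI_a(X)\,dt=o(T)$ and $X(T)=Tp+o(T)$. So $h(Tp)=e^{|p|^2T+o(T)}$ by \eqref{harnack}. In \eqref{semi} at $x=0$, keep only the unit ball around $Tp$. Proposition~\ref{ldp} yields $S(1,0,p)\ge E+|p|^2=\Sigma(p)+\frac12|p|^2$, which excludes \eqref{sub}.

\smallskip\noindent{\em Proof of (iii).} If $h=\int h'\,d\nu(h')$ with $h(0)=h'(0)=1$, then
\be\label{mix}
\P^h_0=\int\P^{h'}_0\,d\nu(h').
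\ee
By Lemma~\ref{lem:rest}, almost all minimal components of a ground state are therefore ground states. So it is enough to show that $H$ has a ground state, and we argue by induction on $d$.

If $\Sigma>E_*$ outside the origin, then $E_*$ is an eigenvalue by the HVZ theorem~\cite{HS}. Its eigenfunction is positive and bounded. Otherwise take a unit vector $\omega$ with $\Sigma(\omega)=E_*$. Then $\vc(\omega)=0$, and $H^{a(\omega)}$ has a minimal ground state $\varphi$ by induction. By (i), $h_{v\omega,\varphi}$ is finite for every $v>0$. Normalized at the origin, these functions converge along a sequence $v\to0$ to an $E_*$-harmonic function $h$. By Lemmas~\ref{lem:inertia} and~\ref{lem:max}, their diffusions from $0$ satisfy $|X(t)|\le A(K\br t^\gamma+v\br t)$ with probability at least $1-\eps$, where $K$ depends only on $\eps$. So $\P^h_0(|X(t)|\le AK\br t^\gamma)\ge1-\eps$ for every $t$. The velocity of $h$ is thus zero, and Lemma~\ref{lem:rest} completes the proof of Theorem~\ref{th3}.

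\section{Proof of Theorem~\ref{th4}}\label{s:4}

By the Harnack inequality we may assume that $K_E(\cdot,y_n)$ converges locally uniformly to an $E$-harmonic function $h$. Put $L_n=|y_n|$. Let $\P_n$ be the mixture of the bridges $\B^\zeta_{0,y_n}$ in which the length $\zeta$ has density $e^{E\zeta}k_\zeta(0,y_n)/G_E(0,y_n)$. On $\{\zeta>t\}$, the law of the path up to time $t$ has density $e^{-\int_0^t(V-E)}K_E(X(t),y_n)$ with respect to Wiener measure. By Scheff\'e's lemma, it converges in total variation to the restriction of $\P^h_0$.

Fix $\kappa>0$. The geodesics to $\omega$ form a compact set, and their durations are bounded below by some $s_0>0$. For a geodesic $\xi$ with initial velocity $p$, choose $s\in(0,s_0)$ with $\xi(s)=sp$. Let $\eta$ be given by Lemma~\ref{lem:cone} for $p$ and $\min(\kappa,\kappa_p)$. By compactness, finitely many such triples $(p_i,s_i,\eta_i)$ suffice for every geodesic to satisfy $|\xi(s_i)-s_ip_i|<\eta_is_i$ for some $i$.

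Let $N_i$ be the integer part of $s_iL_n$. The joint density of $\zeta$ and of the $X(N_i)$ is a product of kernels $k$, multiplied by $e^{E\zeta}/G_E(0,y_n)$. The bounds \eqref{gauss} allow us to discard large positions and large or small values of $\zeta/L_n$. By Proposition~\ref{ldp} and Laplace's method, the vector $(\zeta,(X(N_i))_i)/L_n$ then approaches in probability the set of its values on geodesics. So with probability tending to one, there is $i$ such that $\zeta>N_i$ and $|X(N_i)-N_ip_i|\le\eta_iN_i$.

Given $\zeta>N_i$ and $X(N_i)$, the path on $[0,N_i]$ is a bridge. By Lemma~\ref{lem:cone}, for each $\eps>0$ there is $T_0$ such that, for every $T$,
\[
\P^h_0\bigl(\text{for some }i,\ |X(t)-tp_i|\le\kappa t\text{ on }[T_0,T]\bigr)\ge1-\eps .
\]
Let $T\to\infty$, then $\eps\to0$, then $\kappa\to0$. The velocity under $\P^h_0$ belongs almost surely to the closure of $\mathcal P_E(\omega)$. By \eqref{mix}, so does the velocity of almost every minimal component of $h$. Theorem~\ref{th2} identifies these components, and Theorem~\ref{th4} follows.

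\end{document}
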